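\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Pp}{\mathbb P}
\newcommand{\M}{\mathbf M}\newcommand{\F}{\mathcal F}\newcommand{\Y}{\mathcal Y}
\newcommand{\ep}{\varepsilon}\newcommand{\pa}{\partial}
\DeclareMathOperator{\Dec}{Dec}\DeclareMathOperator{\Ler}{Ler}

\title[A mixed Hodge structure on $L^p$ cohomology]{A mixed Hodge structure on the $L^p$ cohomology of singular projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex projective variety with arbitrary singularities. We prove that, for all but finitely many $p$, the $L^p$ cohomology of its regular part, taken for the Fubini--Study metric, carries a canonical mixed Hodge structure. This structure is compatible with changes of the exponent and with Deligne's mixed Hodge structure on the regular part. We also prove that varieties which are conjugate under an automorphism of $\C$ have the same $L^p$ Betti numbers, for all but finitely many $p$.
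\end{abstract}

\maketitle

\section{Introduction}

Cheeger, Goresky and MacPherson \cite{cgm} proposed to recover Hodge theory on a singular projective variety from the square integrable forms on its regular part. For isolated singularities this program was developed in \cite{hp,oh,ps}. Other exponents were studied on cones and horns \cite{bgm,y}, where $L^p$ cohomology is an intersection cohomology. For general singularities, Valette determined the two ends of the range of exponents.

\begin{thm}[\cite{v}]\label{thm_v}
Let $M\subset\R^D$ be a bounded subanalytic manifold. For $p$ close to $1$, its $L^p$ cohomology is its singular cohomology. If $\overline M\setminus M$ has codimension at least $2$ and $p$ is large, it is the intersection cohomology of $\overline M$ in the top perversity.
\end{thm}

The Hodge decomposition and the duality theorem of \cite{v24} concern the same exponents. In between, a singularity may shrink at different rates in different directions, and integrability depends on these rates. For a complex variety, both groups in Theorem \ref{thm_v} carry mixed Hodge structures. It is therefore natural to ask whether the intermediate groups do as well. The usual tools do not apply, since there is neither a topological description to start from nor a substitute for the K\"ahler identities.

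We show that the answer is positive for every projective variety, up to finitely many values of $p$ (Theorem \ref{thm_main}). The groups are obtained by an algebraic construction, and their dimensions are consequently unchanged when the variety is conjugated (Theorem \ref{thm_gal}). We prove nothing at the exceptional exponents. These often include $p=2$, so the conjecture of \cite{cgm} is not addressed here.

The main idea is to turn a condition on volumes into a Leray filtration. To a point $x$ we attach auxiliary points $y_1,y_2,\dots$ that approximate it more and more closely. A chain has small volume exactly when the $y_i$ can be chosen along it so as to vary in sets of small dimension. This is a condition on the tower of projections that forget the $y_i$ one at a time. The tower is algebraic, and Saito's theory \cite{sa} applies to suitable models of it.

Chains of small volume also underlie the metric homology of \cite{bb} and the vanishing homology of \cite{vv}. The Hodge theoretic nature of the Leray filtration of an algebraic map, and its relation to d\'ecalage, are the subject of \cite{ar,dm}.

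\subsection*{Organization of the article}
The results are stated in section \ref{sec_frame}. In section \ref{sec_cur} we replace $L^p$ forms by currents of finite weighted mass. Section \ref{sec_lip} describes the Lipschitz geometry of subanalytic families, which is used in section \ref{sec_def} to deform these currents into subanalytic chains. Section \ref{sec_ler} expresses the weighted volume of such chains by sheaves. The main theorems are proved in section \ref{sec_proof}.

\section{Framework and main results}\label{sec_frame}

\subsection{Some notations}
Throughout, $X$ is a reduced subvariety of pure dimension $n$ of $\Pp=\Pp^N(\C)$. We set $m=2n$, $M=X_{reg}$ and $S=X\setminus M$. We embed $\Pp$ in some $\R^D$ by orthogonal projectors, scaled so that $|x-y|$ is the sine of the angle between the lines $x$ and $y$. The distance to the empty set is $1$, and $\delta=d(\cdot,S)$.

``Subanalytic'' means globally subanalytic. A \emph{family} of sets, maps or chains depends subanalytically on a small parameter $t>0$, and we put $L=\log(1/t)$. The constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ do not depend on $t$. We often use the following fact \cite{yc}.

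\begin{enumerate}
\item[(Y)] If $Z$ is a family of sets of dimension at most $d$, the part of $Z$ in a ball of radius $r$ has $d$-volume $\lesssim r^d$. For $r'\le r$, it is covered by $O((r/r')^d)$ balls of radius $r'$.
\end{enumerate}

Currents \cite{fe} are currents of the manifold $M$, with no condition on the support, and $\|T\|$ is the mass measure of $T$. In particular, the boundary of a subanalytic chain is taken modulo $S$.

\subsection{$L^p$ cohomology}
We write $H^j_p(M)$ for the cohomology of the complex of smooth real forms $\omega$ on $M$ such that $\omega$ and $d\omega$ are $L^p$. Weakly differentiable forms give the same groups \cite[\S3]{v}. As $M$ has finite volume, there are natural maps
\begin{equation}\label{eq_maps}
H^j_{p'}(M)\longrightarrow H^j_p(M)\longrightarrow H^j(M,\R),\qquad p\le p'.
\end{equation}

\begin{dfn}
An exponent $p_0\in(1,\infty)$ is \emph{regular} for $X$ if the first map is an isomorphism for all $j$ and all $p\le p'$ close to $p_0$.
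\end{dfn}

\subsection{The main theorems}

\begin{thm}\label{thm_main}
All but finitely many exponents are regular. For regular $p$, the space $H^j_p(M)$ is finite dimensional and underlies a rational mixed Hodge structure, which depends only on $p$, $j$ and the algebraic variety $X$. For regular $p\le p'$, the maps \eqref{eq_maps} are morphisms of mixed Hodge structures, where $H^j(M)$ carries Deligne's structure.
\end{thm}

\begin{cor}\label{cor_sub}
For regular $p$, the classes of $H^j(M)$ that have an $L^p$ representative form a rational mixed Hodge substructure.
\end{cor}

\begin{thm}\label{thm_gal}
Let $X'$ be obtained from $X$ by a field automorphism of $\C$. If $p$ is regular for both varieties, then $\dim H^j_p(X_{reg})=\dim H^j_p(X'_{reg})$ for all $j$.
\end{thm}

From now on we fix $k\in\{0,\dots,m\}$ and write $H_p$ for $H^{m-k}_p(M)$.

\section{On $L^p$ forms and currents}\label{sec_cur}

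We regularize currents by averaging along flows, as de Rham did. The flows come from a Lipschitz stratification. This leads to a weight which is made of distances to \emph{complex} subvarieties, a point that will be essential in section \ref{sec_proof}.

\subsection{Lipschitz vector fields}

\begin{pro}\label{pro_fields}
Let $Z^j\subset X$, $j<n$, be subvarieties with $\dim Z^j\le j$. There are subvarieties $X^0\subset\dots\subset X^n=X$ with $Z^j\subset X^j$, $\dim X^j\le j$ and $S\subset X^{n-1}$, and finite sets $\Xi_1,\dots,\Xi_n$ of Lipschitz vector fields on $X$, tangent to $M$, such that, with $d_j=d(\cdot,X^j)$:
\begin{enumerate}[(i)]
\item The fields of $\Xi_j$ vanish on $X^{j-1}$. At $x\in X^j$, the matrix of their values has $2j$ singular values $\gtrsim d_{j-1}(x)$.
\item Along each of these fields $\xi$, the Dini derivatives satisfy $|\xi d_i|\lesssim d_i$ and $|\xi\delta|\lesssim\delta$.
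\end{enumerate}
\end{pro}

\begin{proof}
Let $C\subset\C^{N+1}$ be the cone over $X$. By Mostowski's theorem \cite{mo} (see also \cite{pa}), the germ $(C,0)$ has a complex analytic Lipschitz stratification, with skeleta $\{0\}=C^0\subset\dots\subset C^{n+1}$, compatible with $C_{sing}$ and the cones over the $Z^j$. We use two of its properties. First, if $P_x$ is the orthogonal projection onto the tangent space of the stratum through $x$, the fields $d(x,C^{j-1})P_xe$ are Lipschitz on $C^j$, for $e$ in a real orthonormal basis. Second, they extend to Lipschitz fields on $C$ that are tangent to the strata.

Let $\xi$ be such an extension. The fields $\ep^{-1}\xi(\ep x)$ are uniformly Lipschitz, so they converge along a sequence $\ep\to0$. The sets $\ep^{-1}C^j$ converge to the tangent cone $T^j$ of $C^j$, which is algebraic. The limit fields vanish on $T^{j-1}$ and have $2j$ singular values $\ge d(x,T^{j-1})$ on $T^j$. Their flows are bi-Lipschitz and preserve $C_{sing}$ and every $T^i$.

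Set $X^j=\Pp(T^{j+1})$. Project the limit fields of index $j+1$ to $X$, using finitely many local sections of the unit sphere over $\Pp$ and cut-off functions. This loses at most two singular values, and gives $\Xi_j$.
\end{proof}

By \L ojasiewicz's inequality, for a large integer $\nu$ the fields $\delta^\nu P_xe$ are Lipschitz, where $P_x$ now projects $\R^D$ onto $T_xM$. We add them to $\Xi_n$ and set
\[
\rho_j=\max(d_j,\delta^\nu),\qquad V=(\rho_0\cdots\rho_{n-1})^2 .
\]
Then $|\xi|\lesssim\rho_{j-1}$ for $\xi\in\Xi_j$. Let $\psi_v$, $v=(v_\xi)$, be the composite of the flows of all the fields $\xi$ at the times $v_\xi$, where those of $\Xi_n$ act first, then those of $\Xi_{n-1}$, and so on. For bounded $v$, the $\psi_v$ are uniformly bi-Lipschitz homeomorphisms of $M$, and $\rho_j\circ\psi_v\sim\rho_j$.

\begin{lem}\label{lem_density}
There is $\tau_0>0$ with the following property. If $\tau\le\tau_0$ and the $v_\xi$ are independent and uniform in $[0,\tau]$, then for every $x\in M$ the law of $\psi_v(x)$ has density $\lesssim\tau^{-m}/V(x)$.
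\end{lem}

\begin{proof}
Fix a small $\ep$, and call $j$ a \emph{gap} if $j=n$ or $\rho_j(x)\le\ep\rho_{j-1}(x)$. At a gap, $\Xi_j$ has $2j$ singular values $\gtrsim\rho_{j-1}(x)$ at $x$. For $j=n$ this holds by construction. For $j<n$, compare $x$ with a nearest point of $X^j$.

Go through the gaps in increasing order. At the gap $j$, select fields of $\Xi_j$ until $2j$ fields have been selected in total, each value at $x$ being at distance $\gtrsim\rho_{j-1}(x)$ from the span of the previous ones. We get $m$ vectors whose directions are uniformly independent and whose lengths have product $\sim V(x)$.

Before the flow of $\xi\in\Xi_j$ acts, $x$ has moved by $O(\tau\rho_{j-1})$. The later flows differ from the identity by $O(\tau)$-Lipschitz maps. Hence increasing $v_\xi$ by $h$ changes $\psi_v(x)$ by $h\xi(x)+O(\tau\rho_{j-1}|h|)$. For small $\tau$, the point $\psi_v(x)$ is thus a uniformly bi-Lipschitz function of the $m$ selected variables $|\xi(x)|v_\xi$, the others being fixed. The lemma follows.
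\end{proof}

\subsection{Regularizing operators}
For $\mu\in\N^n$, let $M_\mu$ be the set where $r_j/2<\rho_j\le r_j:=2^{-\mu_j}$ for all $j$, and let $V_\mu=\prod r_j^2$. A point of $M_\mu$ is within $r_j$ of $X^j$. Applying (Y) to $X^0,X^1,\dots,X$ in turn gives
\begin{equation}\label{eq_vol}
\mathrm{vol}(M_\mu)\lesssim (r_0/r_1)^2(r_1/r_2)^4\cdots r_{n-1}^{2n}=V_\mu .
\end{equation}
For a current $T$ and $1<p<\infty$, set
\[
\M_s(T)=\int V^{-s}d\|T\|,\qquad |T|_{(p)}=\big\|\big(V_\mu^{1/p-1}\|T\|(M_\mu)\big)_\mu\big\|_{\ell^p}.
\]
If $s'<s=1-1/p$, then $\M_{s'}(T)\lesssim|T|_{(p)}\lesssim\M_s(T)$. Let $\mathcal N_p$ be the complex of currents with $|T|_{(p)}+|\pa T|_{(p)}<\infty$.

\begin{pro}\label{pro_reg}
Regarding forms as currents gives $H_p\simeq H_k(\mathcal N_p)$.
\end{pro}

\begin{proof}
By \eqref{eq_vol} and H\"older's inequality, $|T|_{(p)}$ is finite for an $L^p$ form $T$. Let $\mathcal RT$ be the average of $\psi_{v*}T$, for $\tau=\tau_0$. Let $\mathcal A$ be the average of the operators defined by the homotopies $(\psi_{uv})_{u\in[0,1]}$, so that
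\[
T-\mathcal RT=\pa\mathcal AT+\mathcal A\pa T.
\]
Up to a constant, $\|\mathcal AT\|$ is bounded by the average of $\psi_{uv*}\|T\|$. So $\mathcal A$ is bounded both for $|\cdot|_{(p)}$ and on $L^p$ forms. By Lemma \ref{lem_density}, the density of $\|\mathcal RT\|$ on $M_\mu$ is $\lesssim V_\mu^{-1}\sum\|T\|(M_{\mu'})$, summed over $|\mu'-\mu|\lesssim1$. By \eqref{eq_vol}, its $L^p$ norm is $\lesssim|T|_{(p)}$. Thus $\mathcal R$ is a homotopy inverse of the inclusion.
\end{proof}

\section{Lipschitz properties of subanalytic families}\label{sec_lip}

Our starting point is \cite[Lemma 2.2.3]{vinf}, in the form recalled in \cite[\S4.1]{v}. Applied to cones $\{(t,tx)\}$, it reads as follows.

\begin{thm}[Valette]\label{thm_prep}
Take finitely many families of subsets of a ball of $\R^D$ and of nonnegative functions on this ball. After a family of uniformly bi-Lipschitz embeddings of the ball into $\R^D$, there is a cell decomposition compatible with the sets, whose graph cells are graphs of uniformly Lipschitz functions of $x'=(x_1,\dots,x_{D-1})$. On each cell, each function is $\sim g(x')|x_D-\zeta(x')|^\alpha$, with $\alpha\in\Q$ and $\zeta$ uniformly Lipschitz.
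\end{thm}

Here and in the next proposition, if the data do not depend on $t$, then neither does the result.

\subsection{A monomial model}
A \emph{monomial} is a product of rational powers of $t$ and of the nonzero coordinates of $\lambda\in[0,1]^D$. A \emph{monomial set} is a Boolean combination of conditions $\lambda_i=0$ and of inequalities between monomials. In the coordinates $L$ and $a_i=-\log\lambda_i$, it is a finite union of rational cones. The next statement is a variant of the Lipschitz triangulations of \cite{vlt}.

\begin{pro}\label{pro_fold}
Take a bounded family of compact sets $Z\subset\R^D$, with finitely many families of subsets and of nonnegative functions. There are a finite partition of $Z$ into families, compatible with the subsets, and a family of continuous maps $\lambda:Z\to[0,1]^D$ such that, for all pieces $\sigma,\sigma'$:
\begin{enumerate}[(i)]
\item $\lambda$ is injective on $\overline\sigma$ and multiplies the lengths of paths in $\sigma$ by a factor $\sim1$;
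\item $\lambda(\overline\sigma\cap\sigma')$ is a monomial set;
\item on $\sigma$, each function is zero or $\sim$ a monomial.
\end{enumerate}
\end{pro}

\begin{proof}
We first note a consequence of (i)--(iii). Let $h$ be one of the functions, assume it bounded and uniformly Lipschitz, and let $\tilde h$ be the piecewise monomial function given by (iii). \emph{Then $\tilde h\le1$ is continuous, and has bounded derivative on each piece.}

Indeed, in the coordinates $\lambda$ on $\overline\sigma$, the function $\tilde h(t,\lambda)$ is the uniform limit of $h(t^q,\lambda^q)^{1/q}$ as $q\to\infty$. This gives continuity and $\tilde h\le1$. Now consider a relatively open cone on which the order of $\tilde h,\lambda_1,\dots,\lambda_D$ is fixed. Take a short segment in it along which only the coordinates $\lambda_i<\tilde h$ vary. Its $q$-th power is a path of length $o(\min\tilde h^q)$. Since $h$ is Lipschitz, $\tilde h$ must be constant on the segment. So $\tilde h$ is a monomial in $t$ and the coordinates $\lambda_i\ge\tilde h$, and its derivative is bounded.

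We argue by induction on $D$, the case $D=0$ being trivial. Apply Theorem \ref{thm_prep}. Extend the graph functions and the $\zeta$ to Lipschitz functions on $\R^{D-1}$, add two constants bounding $x_D$, and reorder them as $f_0\le\dots\le f_r$. Put $h_i=(f_{i+1}-f_i)/2$, and cut each band $(f_i,f_{i+1})$ in the middle.

On a half band, let $f$ be the adjacent function $f_i$ or $f_{i+1}$, and let $y=|x_D-f(x')|\le h_i$. As $\zeta$ lies outside the band, $|x_D-\zeta|\sim\max(y,|f-\zeta|)$. Apply the induction hypothesis to the projection of $Z$, the functions $h_i$, $g$ and $|f-\zeta|$, and the subsets over which a given graph or band lies in a given cell. Define
\[
\lambda_D=y\,\tilde h_i/h_i ,
\]
with the value $0$ where $h_i=0$. By the first part of the proof, $\lambda_D$ is continuous, and the map $(x',y)\mapsto(x',\lambda_D)$ and its inverse have bounded derivatives over each piece. A closed half band becomes $\{0\le\lambda_D\le\tilde h_i\}$. Cutting it along the monomials equivalent to the $|f-\zeta|$ gives (i)--(iii).
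\end{proof}

\subsection{Collapsing neighborhoods}

\begin{lem}\label{lem_collapse}
Let $r$ be a positive rational power of $t$. Given finitely many families $Z\subset\Pp$, there is a family of continuous maps $\kappa:\Pp\to\Pp$, with $|\kappa(x)-x|\lesssim r$, that sends the $r$-neighborhood of each $Z$ to a set of dimension at most $\dim Z$.
\end{lem}

\begin{proof}
Using a tubular retraction onto $\Pp$, it suffices to construct a map from a ball to $\R^D$. We do so by induction on $D$, for $Cr$-neighborhoods with $C$ arbitrary. The inverse of the embedding in Theorem \ref{thm_prep} extends to a subanalytic Lipschitz map. We may therefore assume that each $Z$ is a band, or lies in the graph of a Lipschitz function $f_i$.

Let $\kappa'$ be the map associated with the projections of the sets $Z$ to $\R^{D-1}$. For a large constant $C'$, put
\[
\kappa(x)=\Big(\kappa'(x'),\ x_D-\mathrm{length}\{u\le x_D:\ \min_i|u-f_i(\kappa'(x'))|\le C'r\}\Big).
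\]
Near a graph, the last coordinate is a function of $\kappa'(x')$. Near a band, it adds at most one dimension.
\end{proof}

\section{Deformation of currents}\label{sec_def}

\subsection{The deformation theorem}
Let $s\in(0,1)$ be rational. The weight $w$ is either $\min(V^{-s},1/t)$ or $V^{-s}$. In the second case nothing depends on $t$, and we put $L=0$. Set
\[
\M^q(T)=\int w\,(1+L+|\log V|)^q\,d\|T\| .
\]

\begin{thm}\label{thm_def}
Given finitely many families in $X$, there is a finite subanalytic cell decomposition $K$ of $X$, compatible with them and with $S$, such that the following holds when $L$ is a multiple of a suitable integer. If $\pa T$ is a cellular chain and the right side below is finite, then $T=P+\pa R$ with $P$ cellular and
\[
\M^q(P)+\M^q(R)\lesssim\M^{q+D}(T)+\M^{q+D}(\pa T).
\]
\end{thm}

\begin{proof}
{\bf Step 1: the cells.} Apply Proposition \ref{pro_fold} to the given families, to $S$ and to the $\rho_j$. After sorting the coordinates of $\lambda$ and subdividing, we may assume that
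\[
0=a_0\le a_1\le\dots\le a_D\le\infty .
\]
A \emph{wall of level $j$} is a hyperplane $a_j=\ell(L,a_1,\dots,a_{j-1})$, with $\ell$ a rational linear form. We use finite sets of walls that contain the walls $a_j=a_{j-1}$ and, for any two walls $\ell,\ell'$ of the same level, the wall $\ell=\ell'$ if this equation defines one. Such a set gives a cylindrical decomposition, in which $a_j=\infty$ counts as a graph. Choose one compatible with all our monomial sets, and pull it back to the pieces of $X$. Closures of cells are then unions of cells. We can arrange that $\log w=\omega+O(1)$ on each cell of $M$, with $\omega$ linear.

For a cell $\sigma\subset M$, let $J$ be the set of levels at which it is a band. Because the $a_i$ increase, its volume form is $\sim\prod_{i\in J}e^{-a_i}da_i$. Put
\[
u^\sigma_j(L,a_1,\dots,a_j)=\sup\Big(\omega-\sum_{i\in J,\ i>j}a_i\Big),
\]
the supremum being taken over the fiber of $\sigma$. If the exponential of the expression in parentheses is not integrable on this fiber, put $u_j^\sigma=\infty$ instead. Otherwise $u^\sigma_j$ is linear. For $j=D,\dots,1$ in turn, add walls of level $\le j$ so that
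\begin{equation}\label{eq_signs}
u^\sigma_j-u^{\sigma'}_j\ \text{ and }\ u^\sigma_j-u^{\sigma'}_j+a_j\ \text{ have constant signs on the cells.}
\end{equation}
Doing so only restricts the functions $u_i^\sigma$, $i\ge j$, to smaller cells. The result is $K$.

We also use an infinite refinement, given by the conditions
\[
a_j-\ell(0,a_1,\dots,a_{j-1})\in N_j^{-1}\Z .
\]
The integers $N_D,\dots,N_1$ are chosen successively so that it is cylindrical. It refines $K$ when $L$ is a multiple of a suitable integer. Its cells, which we call \emph{fine}, have finitely many shapes up to translation.

A \emph{$j$-cell} is the part $\sigma$ of a cell of $K$ in $M$ that lies over a fine cell of the $(a_1,\dots,a_j)$-space. Here $j$ is a level, not a dimension: $0$-cells are the cells of $K$, and $D$-cells are fine. The \emph{size} of a $j$-cell is
\[
|\sigma|=\exp\Big(u_j^\sigma-\sum_{i\in J,\ i\le j}a_i\Big),
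\]
which is well defined up to a bounded factor. Let $\Lambda_j$ be $1+L$ plus the largest finite number among $a_0,\dots,a_j$.

If $|\sigma|<\infty$, then $\sum_Ja_i-\omega$ is positive on those extremal rays of the cone of the cell on which $L=a_j=0$. In a point of $\sigma$, the other rays have coefficients $O(\Lambda_j)$. Therefore
\begin{equation}\label{eq_size}
|\sigma|\lesssim\int_\sigma w\Lambda_D^q\lesssim|\sigma|\Lambda_j^{q+D}.
\end{equation}
For a sum $T=\sum z_\sigma\sigma$ of $j$-cells, set $\mathbf N_j(T)=\sum|z_\sigma|\,|\sigma|\,\Lambda_j^{q+D}$.

\smallskip
{\bf Step 2: deformation onto fine cells.} First replace $T$ by $\mathcal RT+\mathcal A\pa T=T-\pa\mathcal AT$. For some $C$, the set $\{\Lambda_D>C(1+L+u)\}$ has volume $\lesssim e^{-u}$. By Lemma \ref{lem_density}, the new current has $\int w\Lambda_D^{q+D}d\|T\|$ bounded by the right side in the theorem. Note also that $|\log V|\lesssim\Lambda_D$.

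We now apply the Federer--Fleming method. On a fine cell, let $v_j\in(0,1)$, $j\in J$, be the affine coordinate across the band of level $j$, and let $h_j$ be the width of this band. The metric is $\sim\sum_Je^{-2a_j}h_j^2\,dv_j^2$. Choose independent random points $b_j\in[\frac14,\frac12]$ with a continuous density. Let $\phi_j$ equal $0$ on $[0,b_j]$ and $1$ on $[b_j+\ep,1]$, and be affine in between.

The maps $v_j\mapsto\phi_j(v_j)$ glue into a locally Lipschitz map $\Phi$ of $M$ that preserves every closed fine cell. Interpolating linearly between $v_j$ and $\phi_j(v_j)$ gives a homotopy of bounded speed with the same property. Each $h_j$ is nonnegative and affine in each $v_i$, so $h_j\circ\Phi\lesssim h_j$. On a fine cell, all the Jacobians of $\Phi$ and of the homotopy are thus $\lesssim\prod(1+\phi_j')$, which has bounded expectation. This bounds the expected masses of the image and of the homotopy for the restriction of $T$ to each fine cell. The homotopy of $\pa T$ vanishes, because $\pa T$ is cellular.

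Let $\ep\to0$, and let $d$ be the dimension of $T$. The expected mass on faces of dimension $>d$ is $O(\ep)$. For a form $g\,dv_I$ on a face of dimension $d$, its expected pull-back converges boundedly to $\int g$ times a form that does not depend on $g$. So the average of $\Phi_*T$ tends to a sum of fine cells. After taking a weak limit of the homotopies, we may assume that $T$ is a sum of $D$-cells, with $\mathbf N_D(T)$ bounded as required.

\smallskip
{\bf Step 3: from $j$-cells to $(j-1)$-cells.} Let $T$ be a sum of $j$-cells whose boundary is cellular for $K$. We show that $T=T'+\pa R$, where $T'$ is a sum of $(j-1)$-cells, $R$ is a sum of $j$-cells on which $a_j$ is finite, and
\begin{equation}\label{eq_gain}
\mathbf N_{j-1}(T')+\mathbf N_j(e^{a_j/2}R)\lesssim\mathbf N_j(T).
\end{equation}
By \eqref{eq_size}, doing this for $j=D,\dots,1$ proves the theorem.

We treat the fine cells $\tau$ of the $(a_1,\dots,a_{j-1})$-space by decreasing dimension, those of equal dimension simultaneously. Only the bands of $K$ of level $j$ over $\tau$ need attention. Such a band is subdivided into vertices $[i]$ and edges $[i,i+1]$. Let $E$ be the finite complex spanned by the cells of $K$ in $M$ over the band, with the fiberwise boundary $\pa_E$. The part of $T$ over the open band is
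\[
\sum_i g_i\otimes[i]+\sum_i z_i\otimes[i,i+1],\qquad g_i,z_i\in E .
\]
Call $\Theta$ its total size. Over base cells of higher dimension, $T$ already consists of $(j-1)$-cells, and $\pa T$ has no term on an interior vertex. With suitable orientations, it follows that $z_i-z_{i-1}=\pa_Eg_i$.

By \eqref{eq_signs}, the cells of $E$ are ordered by size in the same way all along the band. Gaussian elimination, as in \cite{ba}, gives a new basis in which each vector is a multiple of a cell plus smaller cells, and in which $\pa_E$ sends some basis vectors to distinct basis vectors and kills the others. This change of basis alters sizes by bounded factors. Write $\alpha_x(i)$ for the size of $x\otimes[i]$, and $\beta_x(i)=e^{-a_j}\alpha_x(i)$ for that of $x\otimes[i,i+1]$. Each is infinite or an exponential function of $a_j$, and each $\alpha_x$ is comparable with each $\beta_y$ by \eqref{eq_signs}.

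We choose $r_i\in E$ with $r_i-r_{i-1}=g_i$, one coordinate at a time.
\begin{enumerate}[(a)]
\item If $\pa_Ex=y$, $\alpha_x\le\beta_y$ and $\alpha_x<\infty$, take $r_i^x=z_i^y$.
\item Otherwise, let $r^x$ vanish at the end of the band where $\alpha_x$ is largest, taking the far end if $\alpha_x$ is constant. At an infinite end this means that $r_i^x\to0$. If $\alpha_x=\infty$, then $r^x=0$.
\end{enumerate}
In both cases $|r^x_i|\,\alpha_x(i)\lesssim\Theta$ for all $i$.

The vector $z=z_i-\pa_Er_i$ does not depend on $i$. In case (a), $z^y=0$. In case (b) with $\pa_Ex=y$, either $r^x=0$ or $\beta_y\le\alpha_x$. Hence $|z^y|\,\beta_y(i)\lesssim\Theta$ for every $y$ and $i$. If the band is unbounded and $\beta_y$ does not decay, then $z_i^y\to0$, and $r_i^x\to0$ in case (b), so $z^y=0$. Thus the product of $z$ with the whole band is a sum of $(j-1)$-cells of size $\lesssim\Theta$.

Subtract from $T$ the boundary of $R=\sum r_i\otimes[i,i+1]$. This replaces our part of $T$ by that product, together with three kinds of terms.
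\begin{itemize}
\item The terms at the finite ends of the band are $(j-1)$-cells of size $\lesssim\Theta$.
\item The terms over the faces of $\tau$ lose one band of level $<j$. Their total size is thus $\lesssim\Theta\sum_ie^{a_{j-1}-a_j}\lesssim\Theta$. They are treated with the base cells of lower dimension.
\item At an infinite end there is the limit of $r_i\otimes[i]$, a flat chain carried by a set of dimension at most $\dim\tau$. It vanishes if $r_i$ has positive degree \cite[4.1.20]{fe}. In degree zero, $\alpha_x$ is nondecreasing because $w\ge1$. Then $r_i\to0$ by (b), and the limit vanishes again.
\end{itemize}
Finally, $\sum_ie^{(a_{j-1}-a_j)/2}\Lambda_j^{q+D}\lesssim\Lambda_{j-1}^{q+D}$. Summing over the bands gives \eqref{eq_gain}.
\end{proof}

\subsection{Regular exponents}

\begin{cor}\label{cor_reg}
There is a finite set $\Sigma$ such that every $s_0\in(0,1)\setminus\Sigma$ has the following property. There is a finite complex of rational subanalytic chains, of finite $\M_{s'}$ for all $s'$ near $s_0$, whose real span is quasi-isomorphic by inclusion to $\mathcal N_p$ whenever $1-1/p$ is near $s_0$.
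\end{cor}

\begin{proof}
Take $w=V^{-s}$. The map $\lambda$ does not depend on $s$, and the construction of $K$ involves finitely many rational operations and sign tests on $s$. Off a finite set $\Sigma$, its combinatorial type is therefore locally constant. The extremal rays of the cells, and the values of $\sum_Ja_i-\omega$ on them, are rational functions of $s$. Enlarging $\Sigma$, we may assume that these functions are continuous and have locally constant signs.

The argument for \eqref{eq_size} then gives $\ep>0$, independent of the rational $s$ near $s_0$, with two properties. Every cell of finite $\M_s$ has finite $\M_{s+\ep}$. Every $j$-cell satisfies $\M_{s+\ep}(\sigma)\lesssim e^{a_j/2}|\sigma|$.

Choose $s<s_0<s+\ep$, and let $1-1/p$ lie in this interval. Let $T\in\mathcal N_p$ have cellular boundary, and write $T=P+\pa R$ by Theorem \ref{thm_def}. By \eqref{eq_gain}, the part of $R$ produced in Step 3 has finite $\M_{s+\ep}$. Step 2 changes the $\rho_j$ by bounded factors, so it is bounded for $|\cdot|_{(p)}$. Hence $P,R\in\mathcal N_p$. The cellular chains with $\M_s(P)+\M_s(\pa P)<\infty$ form the required complex.
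\end{proof}

In particular, all but finitely many exponents are regular, and $H_p$ is then finite dimensional.

\subsection{Truncated weights}
Fix a rational $s=1-1/p\notin\Sigma$, and let $H\subset H_p$ be the rational homology of the complex in Corollary \ref{cor_reg}. From now on,
\[
w_B=\min(V^{-s},t^{-B}),\qquad w=w_1 .
\]
Let $F^c(w_B)$ be the complex of families $\gamma$ of rational chains such that $w_B$ has integral $\le t^{-c-o(1)}$ on $\gamma$ and on $\pa\gamma$. Write $H^c(w_B)$ for its homology in degree $k$. Constant families give maps $H\to H^c(w_B)$ for $c\ge0$.

\begin{pro}\label{pro_trunc}
There is $c_0>0$ such that, for all large integers $B$ and $0\le c\le c'<c_0$, the map $H\to H^{c'}(w)$ is injective and has the same image as $H^c(w_B)\to H^{c'}(w)$.
\end{pro}

\begin{proof}
Let $K$ be given by Theorem \ref{thm_def} for $w$. By \eqref{eq_size}, the integral of $w$ on a cell $\sigma$ is $t^{-c(\sigma)+o(1)}$ for some number $c(\sigma)$. Let $\gamma\in F^c(w)$ have cellular boundary, and let $K'$ be a second such decomposition, compatible with $\gamma$ and $K$.

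Apply the theorem to $\gamma_t$ and $K$ with $q=D$, and then to the resulting current $R$ and $K'$ with $q=0$. Along a sequence $t\to0$ we get $\gamma=P_t+\pa R_t$, with real chains $P_t$ of $K$ and $R_t$ of $K'$. Their coefficients on the cells with $c(\sigma)>c$ tend to zero. A rational subspace of a finite dimensional space is closed, so $\gamma=P+\pa R$ for rational chains $P$ of $K$ and $R$ of $K'$ that avoid these cells. Thus the cellular chains in $F^c(w)$ compute its homology. There are finitely many $c(\sigma)$, so for some $c_0>0$ the space $H^c(w)$ is finite dimensional and independent of $c\in[0,c_0)$. Substituting $t^B$ for $t$ gives the same for $w_B$.

Now let $\gamma\in F^0(w)$. In a decomposition compatible with $\gamma$, we have $\omega\le\sum_Ja_i$ on each of its cells. So the integral of $w^{1-\ep}$ on $\gamma_t$ is bounded for every $\ep>0$. The subanalytic limit chain $\gamma_0$ therefore has finite $\M_{s'}$ for all $s'<s$. If a constant cycle is the boundary of $\gamma$, it is also the boundary of $\gamma_0$. Its class then vanishes by Corollary \ref{cor_reg}. This proves injectivity.

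Suppose that $\gamma$ is a cycle. The chain swept out by the $\gamma_u$, $0<u<t^B$, has boundary $\gamma_{t^B}-\gamma_0$. Its volume is $O(t^{bB})$ for some $b>0$, so it lies in $F^0(w)$ for large $B$. One such $B$ serves for a basis of $H^0(w)$. The image of $H^c(w_B)$ is thus spanned by constant cycles $\gamma_0$ as above.

By Corollary \ref{cor_reg}, $\gamma_0=P+\pa T$, where $P$ is a real cycle of the finite complex and $\M_{s'}(T)<\infty$, with $s'<s$ as close to $s$ as we wish. After decreasing $s'$ slightly, Theorem \ref{thm_def} for the weight $V^{-s'}$ lets us take $T$ subanalytic. Since $w\le V^{-s'}t^{s'/s-1}$, the cycles $\gamma_0$ and $P$ agree in $H^{c'}(w)\otimes\R$. Being rational, the class of $\gamma_0$ comes from $H$.
\end{proof}

The last paragraph also shows that $H$ consists of the classes of all rational subanalytic cycles of finite $\M_s$. It does not depend on the finite complex, and neither does the map $H\to H^{c'}(w)$.

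\section{Volume as a Leray filtration}\label{sec_ler}

\subsection{The tower}
Fix integers $B$, $Q$ and $l\ge QB$, and put $\eta=t^{1/Q}$. In this section $w$ stands for $w_1$ or $w_B$. For $3\le\theta\le6$ and $e\in\Z$, consider the families
\begin{align*}
\Omega^\theta&=\{(y_1,\dots,y_l,x)\in\Pp^l\times X:\ |y_i-x|\le\eta^{i+\theta}\text{ for all }i\},\\
\Omega^\theta_e&=\Omega^\theta\cap\{w(x)\le\eta^{\theta-e}\}.
\end{align*}
Let $\pi_i=(y_1,\dots,y_i)$. Take a $d$-dimensional chain in $\Omega^\theta$, modulo $\{x\in S\}$. Cut it into pieces on which the rank $r_i$ of each $\pi_i$ is constant, and so is the least $e$ such that the point lies in $\Omega_e^\theta$. The \emph{cost} of the chain is the maximum, over its $d$-dimensional pieces, of
\[
e-\sum_{i=1}^l(d-r_i).
\]
Let $G^c(w,\theta)$ be the homology in degree $k$ of the complex of families of rational chains which have cost $\le c$, as do their boundaries. Put $C_0=8(m+2)$.

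\begin{lem}\label{lem_tower}
Let $c\ge0$ be an integer.
\begin{enumerate}[(i)]
\item The projection to $X$ maps $G^c(w,\theta)$ to $H^{c/Q}(w)$.
\item Every $k$-cycle of $F^{c/Q}(w)$ lifts to a cycle of $\Omega^6$ of cost $\le c+C_0$.
\item If $\theta\ge4$, a class in the kernel of the map in (i) vanishes in $G^{c+C_0}(w,\theta-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The projection of a piece lies within $\eta^i$ of a set of dimension $\le r_i$, for each $i$. By (Y), it is covered by $O(\prod\eta^{-r_i})$ balls of radius $\eta^l$. Its volume is therefore $\lesssim\eta^{\sum(d-r_i)}$, and $w\le\eta^{-e}$ on it.

(ii) Let $\gamma\in F^{c/Q}(w)$ be any chain, and take a decomposition as in Theorem \ref{thm_def} compatible with it. On each cell of $\gamma$ or $\pa\gamma$ we have $w\prod_J\lambda_j\lesssim\eta^{-c}$. Cut the cell into pieces on which the numbers
\[
r'_i=\#\{j\in J:\lambda_j>\eta^{i+7}\}
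\]
are constant. On a piece, the first $r'_i$ coordinates indexed by $J$ define a map whose fibers have diameter $O(\eta^{i+7})$. The piece thus lies within $O(\eta^{i+7})$ of a section of this map, which has dimension $\le r'_i$.

Let $\kappa_i$ be given by Lemma \ref{lem_collapse} for these sections and the radius $\eta^{i+\theta-1/2}$, with $\theta=7$. Define
\[
\varsigma(x)=(\kappa_1\cdots\kappa_lx,\ \dots,\ \kappa_{l-1}\kappa_lx,\ \kappa_lx,\ x)\in\Omega^{\theta-1}.
\]
On a piece, $\pi_i\circ\varsigma$ has rank $\le r_i'$. The sum $\sum_i(|J|-r_i')$ is either $\ge l$, or $\ge\sum_J(Qa_j/L-8)$. In both cases the lifted piece has cost $\le c+C_0$, where in the first case we use $w\le\eta^{-l}$. The same construction works for $4\le\theta\le7$.

(iii) Let $\tilde\gamma$ be a cycle of cost $\le c$ whose projection is $\pa\gamma$, with $\gamma\in F^{c/Q}(w)$. Construct $\varsigma$ for $\gamma$ and the given $\theta$, and let $\kappa_i$ also collapse the images under $y_i$ of the pieces of $\tilde\gamma$. It suffices to join $\tilde\gamma$ to $\varsigma_*\pa\gamma$ by a homotopy of cost $\le c$.

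Put $y_{l+1}=x$. For $i=1,\dots,l$ in turn, move the $i$-th coordinate $y$ along the geodesic from $y_i$ to $\kappa_iy_i$. Then move it along the image under $\kappa_i$ of the geodesic from $y_i$ to $y_{i+1}$. Meanwhile keep the earlier coordinates equal to $\kappa_j\cdots\kappa_{i-1}y$, and the later ones fixed. This ends at $\varsigma(x)$ and stays in $\Omega^{\theta-1}$.

On the product of a piece with the time interval, $\pi_j$ has rank at most $r_j+1$. Indeed, at each stage it is either a function of the original $\pi_j$ and of time, or it factors through a set that $\kappa_j$ has collapsed to dimension $\le r_j$. As $d$ increases by one and $x$ does not move, the cost does not increase.
\end{proof}

\subsection{D\'ecalage}
The d\'ecalage \cite{de} of a complex $\F$ with a finite decreasing filtration $F$ is given by
\[
(\Dec F)^c\F^d=\{a\in F^{c+d}\F^d:\ da\in F^{c+d+1}\}.
\]
Dual complexes carry the increasing filtration $F_c=(F^{c+1})^\perp$. Up to filtered quasi-isomorphism, the dual operation is
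\[
(\Dec F)_c=\{\gamma\in F_{c+d}:\ \pa\gamma\in F_{c+d-1}\}\quad\text{in degree }d.
\]
For a tower of proper maps $W_{l+1}\to\dots\to W_0$, all denoted $\pi$, and a filtered complex of sheaves $\F$ on $W_{l+1}$, set
\[
\Ler\F=R\pi_*\,(\Dec R\pi_*)^l\,\F .
\]
Take $W_i=[0,1]\times\Pp^i$ for $i\le l$ and $W_{l+1}=W_l\times X$, the first coordinate being $t$. Let $\F$ be the constant sheaf $\Q$ on $\Omega^\theta\cap\{x\in M\}$, extended by zero. Filter it so that $\F/F^{e+1}$ is its restriction to $\Omega_e^\theta$.

\begin{lem}\label{lem_ler}
$G^c(w,\theta)$ is dual to the degree $k$ cohomology of the stalk of $\Ler\F/F^{c+1}$ at a small $t>0$.
\end{lem}

\begin{proof}
Let $A$ be the complex of subanalytic chains of the total space of $\Omega^\theta$, modulo $S$. For a closed subanalytic $Z\subset W_i$, let $A_Z$ consist of the chains lying over $Z$. Ranks now refer to the maps to the $W_j$, which leaves $d-r_j$ unchanged for a family. Let $F^{(i)}$ be the filtration defined by bounding $e-\sum_{j\ge i}(d-r_j)$ on a chain and on its boundary.

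Put $\F_{l+1}=\F$ and $\F_i=\Dec R\pi_*\F_{i+1}$. We claim that $(A_Z,F^{(i)})$ is dual to $R\Gamma(Z,\F_i)$ as a filtered complex, naturally in $Z\subset W_i$. For $i=l+1$ this is the classical description of homology by subanalytic chains. Assume it for $i+1$. By proper base change, $(A_Z,F^{(i+1)})$ is dual to $R\Gamma(Z,\mathcal G)$ for $Z\subset W_i$, where $\mathcal G=R\pi_*\F_{i+1}$.

We need one observation. \emph{If $r_i$ drops when we pass from a piece to a piece of its frontier, then so does $r_j$ for every $j>i$.} Otherwise the two pieces have images of the same dimension in $W_j$. A frontier has smaller dimension, so these images share an open subset, and the two values of $r_i$ agree.

Let $D_rA_Z$ be the union of the $A_{Z'}$ for $Z'\subset Z$ of dimension $\le r$. Split a chain according to the value of $r_i$. By the observation, the terms of the boundary that lower $r_i$ do not raise the cost defining $F^{(i+1)}$. It follows that
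\[
F^{(i)}=\Dec F',\qquad\text{where }\ F'_c=\sum_rF^{(i+1)}_{c-r}\cap D_r .
\]
The right side is invariant under filtered quasi-isomorphisms of the system $(A_Z,F^{(i+1)})_Z$. So we may compute it with another system dual to $R\Gamma(Z,\mathcal G)$.

Represent $\mathcal G$ by a filtered complex of sheaves that are constructible for a triangulation \cite[\S8.1]{ks}. Use the simplicial chains of $Z$ with coefficients in the dual stalks, in the limit over subanalytic triangulations. If $g$ has degree $d'$ and filtration index $c$, then $\sigma\otimes g$ receives the new index
\[
c+\dim\sigma-(\dim\sigma+d')=c-d'.
\]
The simplicial boundary preserves this index. So the operation amounts to the d\'ecalage of the coefficients, which proves the claim.

The complex of families is the limit of $A_{[0,\ep]}/A_{\{0,\ep\}}$ as $\ep\to0$, shifted by one. By the observation for $i=0$, the boundary terms over $0$ and $\ep$ do not raise the cost. This filtered complex is thus dual to $R\Gamma_c((0,\ep),\Ler\F)[1]$. Since $\Ler\F$ is constructible, this is its stalk at a small $t>0$.
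\end{proof}

\section{Proof of the main theorems}\label{sec_proof}

The sets $\Omega^\theta_e$ are defined by inequalities and have no Hodge theory of their own. We replace them by unions of components of a special fiber at $t=0$, now regarding $t$ as a complex variable.

\subsection{The sheaves}
Let $Y$ be a smooth projective variety with a simple normal crossing divisor $E$, possibly empty. A \emph{model} of $Y$ is a projective modification $\Y\to Y\times\mathbb A^1$ that is trivial over $t\ne0$, and toroidal for the boundary formed by the special fiber $\Y_0$ and the transform of $E\times\mathbb A^1$.

Let $\overline\Y$ be the part of its Kato--Nakayama space \cite{kn} over the ray $t\in[0,1]$. Let $\widehat\Y$ be the fiber of $\overline\Y$ at $t=0$, and $\varrho:\widehat\Y\to\Y_0$ the natural map. Every point of $\overline\Y$ has a basis of neighborhoods whose parts off the boundary are contractible. Hence $R\varrho_*\Q$ is the complex of nearby cycles of $Y\setminus E$, and the maps $\widehat{\Y'}\to\widehat\Y$ between models have acyclic fibers.

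Put $\widehat Y=\varprojlim\widehat\Y$. Call a bounded complex on $\widehat Y$ \emph{tame} if it comes from some $\widehat\Y$ on which its cohomology is locally constant, of finite rank, over each stratum of $\Y_0$.

\begin{lem}\label{lem_atw}
Let $\pi:Y'\to Y$ be the projection of a product onto a factor with $E=\emptyset$. Any two models of $Y'$ and $Y$ are dominated by models for which $\overline{\Y'}\to\overline\Y$ is a fiber bundle, respecting the horizontal boundary. Its pull-back to a higher model of $Y$ again comes from a model of $Y'$. Moreover, $R\pi_*$ preserves tame complexes and can be computed on these bundles.
\end{lem}

\begin{proof}
We use the relative desingularization theorem of Abramovich, Temkin and W\l odarczyk, in its version for schemes \cite[\S1.2]{atw}. It applies to a morphism of logarithmic varieties with logarithmically smooth target, which is logarithmically smooth over a dense open set $U$ with trivial logarithmic structure. It makes the morphism logarithmically smooth by modifications of source and target that are trivial over $U$. We apply it with $U=\{t\ne0\}$. Further toroidal modifications make the morphism flat, hence integral \cite[\S4]{ak}.

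A proper, logarithmically smooth, integral morphism induces a fiber bundle of Kato--Nakayama spaces. Its fibers are manifolds whose boundary is the horizontal boundary \cite{no}. By integrality, the Kato--Nakayama space of a saturated base change is the topological fiber product.

Real logarithmic vector fields on $\Y$ that annihilate $t$ lift to $\Y'$ by a partition of unity. Their flows preserve the strata, and are locally transitive on the part of $\widehat\Y$ over each stratum. So direct images are locally constant there. Proper base change and the acyclicity of the transition maps give the statement on $\widehat Y$.
\end{proof}

The next lemma turns ordinary truncation on $\widehat Y$ into perverse truncation on algebraic varieties.

\begin{lem}\label{lem_perv}
Let $E=\emptyset$ and let $\F$ be a tame sheaf on $\widehat Y$. On every sufficiently high normal crossing model, $R\varrho_*\F[\dim Y]$ is perverse.
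\end{lem}

\begin{proof}
Let $\F$ come from a normal crossing model $\Y'$, and let $\Y$ dominate its barycentric subdivision. Take a point of $\Y_0$ that lies on exactly $c+1$ components $Z_0,\dots,Z_c$. Its stratum has dimension $\dim Y-c$, and its fiber under $\varrho$ is a union of $c$-dimensional tori. So the stalk lies in degrees $\le c$, as required.

A normal slice in $\widehat\Y$ to the preimage of the stratum is
\[
\Delta=\{r\in\R_{\ge0}^{c+1}:\ r_0\cdots r_c=0\}.
\]
The costalk condition will follow if $R\Gamma_c(\Delta,\F)$ is concentrated in degree $c$.

Let $I_i$ be the set of components of $\Y'_0$ that contain the image of $Z_i$. By the choice of $\Y$ these sets are nested, say $I_0\subset\dots\subset I_c$. The set
\[
\Delta_i=\{r:\ r_i=0,\ r_j>0\text{ for }j>i\}
\]
maps into the stratum indexed by $I_i$, so $\F$ is constant on it. For $i>0$, the set $\Delta_i$ has a factor $[0,\infty)$ and thus no compactly supported cohomology. The remaining set $\Delta_0\simeq\R^c$ contributes in degree $c$ only.
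\end{proof}

Let $\mathcal D(Y)$ be the category of tame complexes $\F$ equipped with lifts of the $R\varrho_*\F$ to $D^b\mathrm{MHM}(\Y_0)$, for all models and compatibly with direct images. We form it as a limit of stable $\infty$-categories, using the lift of Saito's operations in \cite{tu}. For a point, it is the derived category of graded polarizable mixed Hodge structures. By Lemma \ref{lem_atw}, $R\pi_*$ acts on these categories.

Suppose that $E=\emptyset$. By Lemma \ref{lem_perv}, on high models the perverse truncations of the lifts, shifted by $\dim Y$, are lifts of the ordinary truncations of $\F$. They commute with direct images between high models, since this can be tested on the underlying complexes. Thus $\mathcal D(Y)$ has a $t$-structure for which the functor to sheaves on $\widehat Y$ is exact and conservative.

D\'ecalage depends only on the $t$-structure. Indeed, $(\Dec F)^c$ underlies the truncation of Beilinson \cite[Appendix]{be}, which replaces $\mathrm{gr}^e$ by $\tau_{\le e-c}\mathrm{gr}^e$ for all $e$. So $\Dec$ acts on filtered objects of $\mathcal D(Y)$. Since direct images are left $t$-exact, the natural maps $\Dec R\pi_*\to R\pi_*\Dec$ lift as well.

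\subsection{Passing to the special fiber}
Let $\widetilde X\to X$ be a resolution that is an isomorphism over $M$, with normal crossing exceptional divisor $E$. Consider the tower
\[
Y_{l+1}=\Pp^l\times\widetilde X\to\Pp^l\to\dots\to\Pp\to\mathrm{pt},
\]
with the divisor $\Pp^l\times E$ on its top space.

\begin{lem}\label{lem_alg}
Let $g$ be $w_1$, $w_B$ or $\max(|y_i-x|,\eta^{l+7})$. On a sufficiently high model of $Y_{l+1}$, each component $Z$ of the special fiber has an exponent $v_Z(g)\in\Q$ such that $\eta^{1/4}\le g\,t^{-v_Z(g)}\le\eta^{-1/4}$ near $Z$. It is computed from orders of vanishing along $Z$.
\end{lem}

\begin{proof}
Let $T\subsetneq\C^{N+1}$ be an irreducible algebraic cone of dimension $d$. For $x\notin T$, the closure of the set of directions of $z-x$, $z\in T$, is a projective variety of dimension $\le d$ and of bounded degree. Such varieties form a compact family. So there are finitely many linear surjections $\varpi:\C^{N+1}\to\C^{d+1}$, finite on $T$, such that for each $x$ one of them satisfies $|\varpi(z-x)|\gtrsim|z-x|$ for all $z\in T$.

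Let $P_\varpi$ be an equation of $\varpi^{-1}\varpi(T)$. By \cite[Lemma 11.1.4]{ho},
\[
d(x,T)\sim\max_\varpi\,d(x,\{P_\varpi=0\})\sim\max_\varpi\ \min_{\alpha\ne0}\big|P_\varpi(x)/\pa^\alpha P_\varpi(x)\big|^{1/|\alpha|}.
\]
This describes $\delta$ and the $d_j$, while $|y_i-x|$ is the norm of the ideal of the diagonal. Since $g$ is truncated at a power of $t$, we may replace each $|P|$ in these formulas by $\max(|P|,t^A)$, for large $A$.

Thus $g$ is equivalent to an expression built from products, rational powers, minima and maxima of the norms of finitely many ideals $\mathcal I$ cosupported at $t=0$. Take $q$ large, and a model on which all the ideals $\mathcal I^q+(t^i)$, $0\le i\le qA$, are invertible. At every point of this model, one of $\mathcal I^q$ and $(t^i)$ contains the other. So $\log|\mathcal I|/\log t$ oscillates by at most $3/q$ near each component, and the lemma follows.
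\end{proof}

Let $w$ be $w_1$ or $w_B$. Let $Z_e$ be the union of the components whose exponents satisfy the inequalities defining $\Omega_e^{\theta-1/2}$. Points near $Z_e$ lie in $\Omega^{\theta-1}_e$, and points near the other components lie outside $\Omega^\theta_e$. Define a filtered sheaf $\widehat\F$ on $\widehat Y_{l+1}$ as $\F$ was defined, using the sets $\varrho^{-1}(Z_e)$ and extension by zero along the horizontal boundary.

On each high model, $R\varrho_*(\widehat\F/F^{e+1})$ is the restriction to the preimage of $Z_e$ of the nearby cycles of the sheaf $\Q_{\Pp^l\times M}$, extended by zero. Up to a shift, these nearby cycles are mixed Hodge modules, and they are compatible with direct images between models \cite{sa}. So $\widehat\F$ is a filtered object of $\mathcal D(Y_{l+1})$. Consequently
\[
\widehat G^c(w,\theta):=H^k\big(\Ler\widehat\F/F^{c+1}\big)^\vee
\]
is a mixed Hodge structure.

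\begin{pro}\label{pro_factor}
The map $G^c(w,\theta)\to G^c(w,\theta-1)$ factors through $\widehat G^c(w,\theta)$. The map $G^c(w,\theta)\to\widehat G^c(w,\theta)$ is canonical.
\end{pro}

\begin{proof}
Apply Lemma \ref{lem_atw} from the top of the tower to the bottom, pulling back the upper levels each time. We get a tower of fiber bundles $\overline\Y_{l+1}\to\dots\to\overline\Y_1\to[0,1]$, which is therefore a product over $[0,1]$. Transport the sets $\varrho^{-1}(Z_e)$ by this product structure to sets $\Omega'_e$. By compactness, $\Omega^\theta_e\subset\Omega'_e\subset\Omega_e^{\theta-1}$ over $M$, for small $t>0$.

The operation $\Ler$ commutes with restriction to fibers and with homeomorphisms of towers. Applied to the $\Omega'_e$, it thus gives $\Ler\widehat\F$. Lemma \ref{lem_ler} now yields the factorization. The first map is dual to cospecialization from $0$ to $t$ for the closed sets $\Omega_e^\theta\cup\varrho^{-1}(Z_e)$. It does not depend on the product structure.
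\end{proof}

\subsection{The mixed Hodge structure}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Corollary \ref{cor_reg}, it is enough to treat rational values $s=1-1/p\notin\Sigma$, since the structure can then be transported to the nearby regular exponents. Take $c_0$ and $B$ from Proposition \ref{pro_trunc}, and choose $Q>3C_0/c_0$. Write $w=w_1$, $c=C_0$, and
\[
\widehat G_1=\widehat G^{c}(w_B,6),\qquad \widehat G_2=\widehat G^{2c}(w,4).
\]
Proposition \ref{pro_factor} and Lemma \ref{lem_tower}(i) give maps
\begin{multline*}
G^{c}(w_B,6)\to\widehat G_1\to G^{c}(w,5)\to G^{2c}(w,4)\\
\to\widehat G_2\to G^{2c}(w,3)\to H^{2c/Q}(w).
\end{multline*}
The composite $\widehat G_1\to\widehat G_2$ is induced by inclusions of unions of components. It is therefore a morphism of mixed Hodge structures.

By Lemma \ref{lem_tower}(ii), every class of $H$ lifts to $G^c(w_B,6)$. By Lemma \ref{lem_tower}(iii), the image of the lift in $G^{2c}(w,4)$ does not depend on the lift. We obtain a canonical map $H\to\widehat G_2$, which is injective by Proposition \ref{pro_trunc}. Its image is contained in that of $\widehat G_1$.

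Conversely, take $\alpha\in\widehat G_1$. Its image in $G^c(w,5)$ comes from $G^c(w_B,5)$. By Proposition \ref{pro_trunc}, it has the same projection to $H^{c/Q}(w)$ as some class of $H$. By Lemma \ref{lem_tower}(iii), the two agree in $G^{2c}(w,4)$. Hence
\begin{equation}\label{eq_formula}
H\simeq\mathrm{Im}\big(\widehat G_1\to\widehat G_2\big).
\end{equation}
We give $H$ this mixed Hodge structure, twisted by $\Q(-n)$. The projection to $X$ induces a morphism from $\widehat G_2$ to $H^k_c(M)^\vee=H^{m-k}(M)(n)$. Here the limit structure of the constant family $M$ is Deligne's structure. So the second map in \eqref{eq_maps} is a morphism.

It remains to compare two constructions, possibly with different embeddings $X\subset\Pp$ and $X\subset\Pp'$. We make a third construction that dominates both. Its points $y''_i$ lie in $\Pp\times\Pp'$, which is harmless because any smooth projective variety containing $X$ can play the role of $\Pp$. Its skeleta contain both sets of skeleta, as Proposition \ref{pro_fields} allows. Its resolution dominates both resolutions, its $\nu$, $B$ and $l$ are large, and its integer $Q''=qQ$ is a multiple of both integers $Q$.

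Let $y_i$ be the $\Pp$-component of $y''_{(i+6)q}$. Repeat each level of the first tower $q$ times, by identity maps, which only rescales the filtration. Then the third tower maps to the first, provided that the levels $0$ and $l$ of the first are repeated some more times. The sets defining the filtrations are respected.

Let $\widehat G_3$ be $\widehat G_2$ computed with these additional d\'ecalages. They only lower the cost, so there is a morphism $\widehat G_2\to\widehat G_3$. The map $H\to\widehat G_3$ is still injective. Indeed, Lemma \ref{lem_tower}(i) survives with $2c$ replaced by $3c$: level $0$ lowers the cost by at most $7(m+1)$, and level $l$ only affects pieces with $r_l<d$, whose weighted volume is $\lesssim\eta^lt^{-B}\le1$.

The map of towers and the transformations $\Dec R\pi_*\to R\pi_*\Dec$ give a morphism $\widehat G_2''\to\widehat G_3$. It sends a lift of a cycle to a lift of the same cycle, so it is compatible with the maps from $H$. The identity of $H$ is thus a morphism from the third structure to the first, and hence an isomorphism. The same holds for the second structure, which proves independence of the choices.

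The same comparison, with a larger value of $s$ in the third construction, shows that the first map in \eqref{eq_maps} is a morphism.
\end{proof}

\subsection{Conjugate varieties}

\begin{proof}[Proof of Theorem \ref{thm_gal}]
Choose skeleta for $X$ as in Proposition \ref{pro_fields}. Choose skeleta for $X'$ that contain their conjugates. Then choose new skeleta for $X$ that contain the conjugates of the latter. With increasing values of $\nu$, this gives three functions $V_1\ge V_2\ge V_3$ on $X$. The functions $V_1$ and $V_3$ come from Proposition \ref{pro_fields} for $X$, while $V_2$ is defined by the data conjugate to those of $X'$. Move $p$ slightly, so that $s$ is rational and avoids the three finite sets $\Sigma$. Take $B$ and $Q$ large.

By \eqref{eq_formula}, $\dim H_p(X')$ is the rank of $\widehat G_1\to\widehat G_2$ for $X'$. On a high tower of models, this map is obtained from nearby cycles, restrictions to unions of components, proper direct images and perverse truncations. After tensoring with $\Q_\ell$, all of these agree with their \'etale counterparts \cite[\S6]{bbd}, \cite[XIV]{sga}. The unions of components are defined by orders of vanishing, and we can use in Lemma \ref{lem_alg} a set of projections that serves both varieties. So this rank equals the rank of $\widehat G_1\to\widehat G_2$ for $X$ and $V_2$.

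Proposition \ref{pro_factor} does not use Lipschitz vector fields, so it applies to $V_2$. Lift the rational classes of $H_p(X)$ using $V_3$, pass through $\widehat G_1\to\widehat G_2$ for $V_2$, and project to $H^{2c/Q}(w)$ for $V_1$. The composite is injective by Proposition \ref{pro_trunc}. Hence $\dim H_p(X)\le\dim H_p(X')$, and equality follows by symmetry.
\end{proof}

\subsection{An example}
We close by comparing a real singularity with complex ones. Consider the real horn over a torus,
\[
\{(r,\,re^{i\alpha},\,r^2e^{i\beta}):\ 0<r<1\}.
\]
Its volume form is $\sim r^3\,dr\,d\alpha\,d\beta$. Integrating along the circles shows that the class of $d\alpha$ has an $L^p$ representative exactly when $p<4$. A class with a nonzero $\beta$-period has one exactly when $p<2$. For $2<p<4$, the classes of degree one with an $L^p$ representative thus form a line.

This cannot happen on a normal projective variety, whatever the rates at which its singularities shrink. There $H^1(M)=IH^1(X)$ is pure of weight one. By Corollary \ref{cor_sub}, the classes with an $L^p$ representative form a subspace of even dimension, for every regular $p$.

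For instance, let $X$ be the normal projective cone defined by an ample line bundle on a simple abelian variety $A$. The bundle may have base points, in which case the induced metric is not the obvious conical one. Since $H^1(M)=H^1(A)$ is an irreducible Hodge structure, for each regular $p$ either every class of degree one has an $L^p$ representative, or only the zero class does.

\end{document}
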